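# Weak condensation at arbitrary temperature ratio and Sone's diagram at small Mach number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady hard-sphere Boltzmann equation in a half-space bounded by a condensed phase. We construct nonnegative weak condensation flows for every far-field temperature and every far-field tangential velocity. These solutions have large amplitude. We also prove that the evaporation curve is real analytic. Finally, below any prescribed Gaussian bound, however large, there are no other nonnegative solutions once the normal velocity is small enough.

## 1. Introduction

### The problem

Write $v=(v_1,v_\perp)\in\mathbb R\times\mathbb R^2$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. In a suitable unit of length, the hard-sphere collision operator is
$$Q(F,G)=Q^+(F,G)-\tfrac12\big(F\nu[G]+G\nu[F]\big),\qquad \nu[G](v)=\int|v-v_*|G(v_*)\,dv_*,$$
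$$Q^+(F,G)(v)=\frac1{4\pi}\iint_{\mathbb R^3\times S^2}|v-v_*|F(v')G(v_*')\,dn\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2n .$$
Both $Q$ and $Q^+$ are symmetric. For $\theta=(U,T)\in\mathbb R^2\times(0,\infty)$ put
$$\mathcal M[p,u,\theta]=\frac{p}{T(2\pi T)^{3/2}}\exp\Big(-\frac{(v_1-u)^2+|v_\perp-U|^2}{2T}\Big),\qquad M_\theta=\mathcal M[1,0,\theta].$$
The wall state is $\theta_w=(0,1)$, and $M_w=M_{\theta_w}$. We study
$$v_1\partial_xF=Q(F,F)\quad(x>0),\qquad F(0)|_{v_1>0}=M_w+h,\qquad F(x)\xrightarrow[x\to\infty]{L^1}M_\infty:=\mathcal M[p,u,\theta_\infty].\tag{1}$$
Here $\theta_\infty=(U_\infty,T_\infty)$. The case $u>0$ is evaporation and $u<0$ is condensation. Sone's problem is the case $h=0$.

For $a>0$ let $w_a=\langle v\rangle^2e^{a|v|^2}$ and $\|F\|_a=\operatorname{ess\,sup}w_a|F|$. We use the same norm for functions on $\{v_1>0\}$. Solutions are understood in the sense of distributions, with $\sup_x\|F(x)\|_a<\infty$. Throughout,
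$$\varepsilon:=|u|+\|h\|_a .$$

### Known results

Formal and numerical work of Sone, Aoki and their collaborators (see [S, BGS]) predicts the following for $h=0$ and small $|u|$. If $u\ge0$, then $u$ determines both $p$ and $\theta_\infty$: this is the *evaporation curve*. If $u<0$, then $\theta_\infty$ is free and only $p$ is determined: this is the *condensation surface*.

The rigorous constructions for (1) concern solutions close to one Maxwellian.

- For a fixed far field, small boundary layers were constructed by Ukai–Yang–Yu [UYY] and Golse [G]. Jiang–Luo–Wu–Yang [JLWY] cover all cutoff kernels and Mach numbers, with a $C^1$ manifold of admissible data.
- Liu–Yu [LY, Theorem 28] describe the local transition from evaporation to condensation, including slowly decaying solutions, by means of invariant manifolds. See also Pogan–Zumbrun [PZ].
- Bernhoff–Golse [BG, Theorem 2.1] construct small solutions, even in $v_\perp$, whose decay is uniform as $u\to0$, subject to two implicit conditions on the data. They leave open whether these conditions are $C^1$ and independent, whether the solution is differentiable in $u$, and whether it is nonnegative. Later work treats abstract linear versions [B] and regularity [Ch].

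Without smallness, one knows necessary conditions on the parameters [BGH, BBW], rigidity at $u=0$ [BGS, §5], and existence results for a truncated kernel [AN].

### New results

Let $\mu(T)$ and $\kappa(T)$ be the viscosity and the heat conductivity, defined in §6. Put
$$V(\theta;\theta_\infty)=\Big(\frac{U-U_\infty}{\mu(T)},\ \frac{5(T-T_\infty)-|U-U_\infty|^2}{2\kappa(T)}\Big).$$
Let $\vartheta(s)$ be the Navier–Stokes profile defined by $\vartheta'=-V(\vartheta;\theta_\infty)$ and $\vartheta(0)=\theta_w$.

**Theorem A (condensation of arbitrary amplitude).** *Let $\Omega\subset\mathbb R^2\times(0,\infty)$ be any compact convex set. Let $a>0$ satisfy $2a\max(1,T+|U|^2/5)<1$ on $\Omega$. There are $\varepsilon_0,c,C>0$ and a Lipschitz function $p_S(u,\theta_\infty,h)$, of class $C^{1,1}$ in $(u,\theta_\infty)$ up to $u=0$, with the following property.*

*If $u<0$, $\varepsilon\le\varepsilon_0$ and $\theta_\infty\in\Omega$, then (1) has a solution with $p=p_S(u,\theta_\infty,h)$, and for all $x\ge0$*
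$$\|F(x)-M_\infty\|_a\le Ce^{-c|u|x},\qquad \|F(x)-M_{\vartheta(|u|x/T_\infty)}\|_a\le C\varepsilon .\tag{2}$$
*If $M_w+h\ge0$, then $F\ge0$. With $p_1,T_1$ as in Theorem B,*
$$p_S(u,\theta_\infty,0)=1+\frac{u}{T_\infty}\Big(p_1+\frac{T_1}2\big(5(T_\infty-1)+|U_\infty|^2\big)\Big)+O(u^2).\tag{3}$$

**Theorem B (analytic evaporation curve).** *Let $0<a<1/2$. There are $\varepsilon_0,\sigma,C>0$ and a real-analytic map $(u,h)\mapsto(p_C,\theta_C,F)$, defined for $\varepsilon<\varepsilon_0$ and equal to $(1,\theta_w,M_w)$ at the origin, such that $F$ solves (1) with $(p,\theta_\infty)=(p_C,\theta_C)$ and*
$$\|F(x)-M_\infty\|_a\le C\varepsilon e^{-\sigma x}.$$
*The derivative of $(p_C,\theta_C)$ in $h$ maps onto $\mathbb R^4$. If $M_w+h\ge0$, then $F\ge0$. For $h=0$,*
$$p_C=1+p_1u+O(u^2),\qquad \theta_C=\big(0,\,1+T_1u+O(u^2)\big),\qquad p_1<0 .$$

**Theorem C (no other solutions).** *Let $0<a<1/2$ and $A>0$ be arbitrary. There are $\varepsilon_0,C_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Let $F$ solve (1), for any $p>0$ and any $\theta_\infty$, with $0\le F\le A/w_a$.*

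1. *If $u\ge0$, then $F$ is the solution of Theorem B.*
2. *If $u<0$, then $p$ and $F$ are uniquely determined in this class by $(u,\theta_\infty,h)$.*
3. *If $u<0$ and $\|F(x)-M_\infty\|_a=O(e^{-C_0|u|x})$, then $F$ is the solution of Theorem B.*

Together these theorems establish Sone's diagram for small $|u|$. Take $\Omega$ and $a$ as in Theorem A, any sufficiently large $A$, and $h=0$. Then a solution with $\theta_\infty\in\Omega$ and $0\le F\le A/w_a$ exists **if and only if**
$$u<0\ \text{ and }\ p=p_S,\qquad\text{or}\qquad u\ge0\ \text{ and }\ (p,\theta_\infty)=(p_C,\theta_C).$$
It is then unique. Off the curve, its decay rate is exactly of order $|u|$.

Theorems A and C are the main advances. Theorem A removes the smallness of $|T_\infty-1|+|U_\infty|$ required by the constructions above. Theorem C assumes no closeness to any Maxwellian.

The existence statement in Theorem B overlaps with [BG, LY]. The rest of Theorem B answers the questions left open in [BG]. Indeed, for $a<1/4$ the small solutions of [BG] are among those of Theorem B, by the local uniqueness proved in §4. For data even in $v_\perp$, the solvability conditions become the two independent analytic equations $p_C=1$ and $T_C=1$, where $T_C$ is the last component of $\theta_C$.

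The threshold in Theorem C depends on $(a,A)$. We do not prove uniqueness without an a priori Gaussian bound.

### Method

We parametrize the slowly varying Maxwellian by three explicit moments of $F$. The remainder then lies in a fixed space, on which a projected collision operator is coercive for every Maxwellian with $u=0$. This lets us follow the solution along an arbitrarily long path of Maxwellians.

Several devices are borrowed. The splitting into small and large velocities follows [Ca], and the reflected slab follows [BCN]. Compactness of the gain term is due to [Li, W]. The entropy flux is used as in [BGS]. Growing exponential weights come from centre manifold theory. Formula (3) rests on a reciprocity relation of the kind studied in [T].

## 2. Preliminaries

Let $X=X_a$ be the space with norm $\|\cdot\|=\|\cdot\|_a$. Let $Y$ be the space with norm $\|S\|_Y=\|\langle v\rangle^{-1}S\|$. The symbol $\rightharpoonup$ denotes bounded weak-$*$ convergence. The map $(p,u,\theta)\mapsto\mathcal M[p,u,\theta]\in X$ is analytic for $T<1/(2a)$.

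**Lemma 1.**

(a) *$\|Q^+(F,G)\|\le C\|F\|\|G\|$. Hence $Q:X\times X\to Y$ is bounded.*

(b) *Let $F_k$ be bounded in $X$ and $G_k\rightharpoonup0$ in $X$. Then $\langle v\rangle^{-1}\nu[G_k]\to0$ uniformly, and $Q^+(F_k,G_k)\to0$ in $L^2$.*

(c) *If in addition $G_k\to0$ in $L^2$, or $F_k$ is a fixed Maxwellian, then $Q^+(F_k,G_k)\to0$ in $Y$.*

*Proof.* (a) Conservation of energy gives
$$\frac{w_a(v)}{w_a(v')w_a(v_*')}\le e^{-a|v_*|^2}\big(\langle v'\rangle^{-2}+\langle v_*'\rangle^{-2}\big).$$
When $n$ is uniform on $S^2$, the component $v_1'$ is uniform on an interval of length $|v-v_*|$. So the spherical mean of $\langle v'\rangle^{-2}$ is at most $\pi/|v-v_*|$. The same holds for $v_*'$. Integration in $v_*$ proves (a).

(b) The functions $\nu[G_k]$ are equi-Lipschitz and tend to zero pointwise. They also satisfy $|\nu[G_k]|\le|v|\,|\int G_k|+C$. This gives the first claim.

Let $\mathcal RG(n,s)$ be the integral of $G$ over the plane $\{z:n\cdot z=s\}$. Carleman's classical representation reads
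$$Q^+(F,G)(v)=c\int\frac{F(z)}{|z-v|}\,\mathcal RG(n,n\cdot v)\,dz,\qquad n=\frac{z-v}{|z-v|}.\tag{4}$$
In polar coordinates it gives
$$|Q^+(F_k,G_k)(v)|\le C\langle v\rangle\int_{S^2}|\mathcal RG_k(n,n\cdot v)|\,dn .$$
By the Fourier slice theorem, $\|\mathcal RG_k\|^2_{L^2(S^2\times\mathbb R)}=c\int|\widehat G_k|^2|\xi|^{-2}d\xi$. This tends to zero, because $\widehat G_k\to0$ pointwise and $\widehat G_k$ is bounded in $L^2\cap L^\infty$. Hence $Q^+(F_k,G_k)\to0$ in $L^2_{\rm loc}$, and by (a) in $L^2$.

(c) By (a), it suffices to prove locally uniform convergence. Use (4) with the two arguments exchanged. In the first case,
$$|Q^+(G_k,F_k)|\le C(\|G_k\|_{L^1}+\|G_k\|_{L^2})\to0 .$$
In the second case, $Q^+(G_k,F_k)(v)=\int\mathsf k(v,z)G_k(z)\,dz$. The kernel $\mathsf k$ is continuous off the diagonal and bounded by $C/|v-z|$. So $v\mapsto\mathsf k(v,\cdot)/w_a$ is continuous into $L^1$, and the convergence is uniform on compact sets. ∎

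### Transport

For a closed interval $I$, let $\mathcal X(I)$ and $\mathcal Y(I)$ be the spaces of measurable functions of $(x,v)$ that are essentially bounded in $x$ in the norms of $X$ and $Y$. Put
$$\mathcal W(I)=\{G\in\mathcal X:\ v_1\partial_xG\in\mathcal Y\}.$$
By default $I=[0,\infty)$. For $G\in\mathcal W$,
$$w_a|G(x,v)-G(y,v)|\le\|G\|_{\mathcal W}\min\big(2,\langle v\rangle|x-y|/|v_1|\big).$$
Thus $G(x)\in X$ is defined for every $x$, and bounded subsets of $\mathcal W$ are equicontinuous into $L^2$. Every bounded sequence in $\mathcal W$ therefore has a subsequence such that $G_k(x_k)\rightharpoonup G(x)$ whenever $x_k\to x$. We call this *weak convergence*.

Let $c\langle v\rangle\le\nu(x,v)\le C\langle v\rangle$. The bounded solution of $v_1\partial_xG+\nu G=S$ with inflow data $\beta$ is given by Duhamel's formula $G=G^{\rm in}+\mathcal TS$. The operator $\mathcal T:\mathcal Y\to\mathcal W$ acts on each $v$ separately. Its kernel is nonnegative and at most $|v_1|^{-1}e^{-c\langle v\rangle|x-y|/|v_1|}$. Hence
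$$\|G(x)\|\le e^{-c\operatorname{dist}(x,\partial I)}\|\beta\|+C\sup_ye^{-c|x-y|/2}\|S(y)\|_Y.\tag{5}$$
In particular,
$$\|\mathcal T1_{|v|>R}S\|_{\mathcal X}\le CR^{-1}\|S\|_{\mathcal X}.\tag{6}$$

**Lemma 2 (positivity).** *Given a compact family of positive Maxwellians in $X$, there is $\delta>0$ with the following property. Let $F\in\mathcal W$ solve $v_1\partial_xF=Q(F,F)$ with nonnegative inflow. If every $F(x)$ is within $\delta$ of the family, then $F\ge0$.*

*Proof.* Fix a large $R$. For small $\delta$ we have $\nu[F]\ge c\langle v\rangle$, and $F>0$ for $|v|\le R$. Write $F=F_+-F_-$. Since $Q^+(F,F)\ge-2Q^+(F_+,F_-)$, Duhamel's formula with $\nu=\nu[F]$ gives
$$F_-\le2\,\mathcal T1_{|v|>R}Q^+(F_+,F_-).$$
By (6) and Lemma 1(a), $\|F_-\|_{\mathcal X}\le CR^{-1}\|F_-\|_{\mathcal X}$, with $C$ independent of $R$. So $F_-=0$. ∎

### Moments

Let $\varphi=(1,v_1,v_2,v_3,|v|^2/2)$, and define
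$$J(F)=\int v_1\varphi F\,dv,\qquad \lambda(S)=\int v_1\big(v_2,v_3,\tfrac13v_1^2\big)S\,dv,\qquad \ell(F)=\lambda(v_1F).$$
Write $M_\theta'b=b\cdot\nabla_\theta M_\theta$ for $b\in\mathbb R^3$. Gaussian integration gives
$$J(M_\theta)=(0,1,0,0,0),\qquad \ell(M_\theta)=\theta,\qquad J(M_\theta'b)=0,\qquad \ell(M_\theta'b)=b.\tag{7}$$
The following subspaces have codimension 8 and do not depend on $\theta$:
$$X_0=\{G\in X:J(G)=0,\ \ell(G)=0\},\qquad Y_0=\Big\{S\in Y:\int\varphi S\,dv=0,\ \lambda(S)=0\Big\}.$$
Note that $v_1X_0\subset Y_0$. For $T<1/(2a)$ define
$$L_\theta=-2Q(M_\theta,\cdot),\qquad \Pi_\theta S=S-v_1M_\theta'\lambda(S),\qquad \mathcal A_\theta=\Pi_\theta L_\theta .$$
By the conservation laws and (7), $\mathcal A_\theta$ maps $X$ into $Y_0$.

Write $L_\theta=\nu[M_\theta]-K_\theta$ and $\mathcal A_\theta=\nu[M_\theta]-\widetilde K_\theta$. By Lemma 1, $K_\theta$ and $\widetilde K_\theta$ are bounded on $X_{a_1}$ for every $0<a_1<1/(2T)$, and
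$$G_k\rightharpoonup0\quad\Longrightarrow\quad K_\theta G_k\to0\ \text{ and }\ \widetilde K_\theta G_k\to0\ \text{ in }Y.\tag{8}$$

Let $(\cdot,\cdot)$ be the inner product of $L^2(M_\theta^{-1}dv)$. We use the following classical facts [CIP, §7.2; BCN]. In this space $L_\theta$ is self-adjoint, with kernel $M_\theta\operatorname{span}\varphi$. Moreover
$$(L_\theta G,G)\ge c(\langle v\rangle G^\perp,G^\perp),$$
where $G^\perp$ is the component of $G$ orthogonal to the kernel.

The kernel is spanned by $M_\theta$, $v_1M_\theta$ and the $M'_\theta b$. By (7), the map $(J,\ell)$ is injective on it. So for $G\in X_0$ the kernel component is controlled by $G^\perp$. Also $(v_1M_\theta'b,G)=0$ whenever $J(G)=0$. Therefore
$$(\mathcal A_\theta G,G)=(L_\theta G,G)\ge c(\langle v\rangle G,G)\qquad\text{for }G\in X_0\cap X_{a_1},\quad a_1>\tfrac1{4T}.\tag{9}$$

Finally, for $\zeta=(\zeta_0,\zeta')\in\mathbb R\times\mathbb R^3$, put $B\zeta=\zeta_0M_w+M_{\theta_w}'\zeta'$. Boundary conditions at $x=0$ are always imposed for $v_1>0$ only.

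## 3. The linear problem along a slowly varying Maxwellian

Let $\mathcal W_0$ and $\mathcal Y_0$ be the subspaces of $\mathcal W$ and $\mathcal Y$ of functions with values in $X_0$ and $Y_0$.

**Lemma 3.** *Fix $\theta$ with $T<1/(2a)$. Each of the following problems has only the zero solution.*

(a) *$v_1\partial_xG+\mathcal A_\theta G=0$, with $G\in\mathcal W_0(\mathbb R)$.*

(b) *The same equation on $[0,\infty)$, with $\theta=\theta_w$, $(G,\zeta)\in\mathcal W_0\times\mathbb R^4$ and $G(0)+B\zeta=0$.*

(c) *$v_1\partial_xG+L_\theta G=0$ on a bounded interval, with $G\in\mathcal W$ and zero inflow.*

*Proof.* Choose $a_1$ with $\max(a,\frac1{4T})<a_1<\frac1{2T}$. Let $K$ be $\widetilde K_\theta$ or $K_\theta$, according to the case. Then
$$G=\big[G^{\rm in}+\mathcal T1_{|v|\le R}KG\big]+\mathcal T1_{|v|>R}KG.\tag{10}$$
The bracket is bounded in $X_{a_1}$. By (6), for large $R$ the operator $\mathcal T1_{|v|>R}K$ has norm at most $1/2$ for both weights $w_a$ and $w_{a_1}$. The Neumann series shows that $\sup_x\|G(x)\|_{a_1}<\infty$. Hence $E(x)=(v_1G(x),G(x))$ is bounded and Lipschitz.

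In cases (a) and (b), inequality (9) gives $E'\le-c(\langle v\rangle G,G)\le-c|E|$. So $E$ is nonincreasing and integrable, and it tends to $0$ at each infinite end.

In case (a) this forces $E\equiv0$, and thus $G=0$.

In case (b), $B\zeta$ is even in $v_1$ and $(v_1B\zeta,G)=0$. Thus
$$E(0)=\big(v_1(G(0)+B\zeta),\,G(0)+B\zeta\big)\le0 .$$
Again $E\equiv0$. So $G=0$, and then $\zeta=0$.

In case (c), $E'=-2(L_\theta G,G)\le0$, while $E\le0$ at the left end and $E\ge0$ at the right end. Hence $L_\theta G=0$. Then $v_1\partial_xG=0$, so $G=0$. ∎

**Proposition 4.** *Let $\Theta\subset\mathbb R^2\times(0,\frac1{2a})$ be compact and convex, with $\theta_w\in\Theta$. There is $C$ such that the following holds for all small $\sigma>0$.*

*Let $\theta:[0,\infty)\to\Theta$ satisfy $|\theta(0)-\theta_w|+\|\theta'\|_\infty\le\sigma$. For every $S\in\mathcal Y_0$ and every $\beta$ with $\|\beta\|<\infty$, there is a unique $(G,\zeta)\in\mathcal W_0\times\mathbb R^4$ with*
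$$v_1\partial_xG+\mathcal A_{\theta(x)}G=S,\qquad G(0)+B\zeta=\beta.\tag{11}$$
*Call a function $\omega\ge0$ admissible if $|\omega'|\le\sigma\omega$. If $\omega$ is admissible, $\|\beta\|\le\omega(0)$ and $\|S(x)\|_Y\le\omega(x)+\sigma\|G(x)\|$, then*
$$\|G(x)\|\le C\omega(x),\qquad|\zeta|\le C\omega(0).\tag{12}$$

*Proof.* **Step 1: an a priori bound.** We claim that, for small $\sigma$, all solutions of (11) satisfy
$$\|G\|_{\mathcal X}+|\zeta|\le C(\|S\|_{\mathcal Y}+\|\beta\|).\tag{13}$$
Otherwise there are solutions with $\sigma_k\to0$, $S_k\to0$, $\beta_k\to0$ and $\|G_k\|_{\mathcal X}+|\zeta_k|=1$. By the equation, $G_k$ is bounded in $\mathcal W$.

Every weak limit of $(G_k,\zeta_k)$ solves problem (b) of Lemma 3. So $\zeta_k\to0$ and $G_k\to0$ weakly. In particular, the inflow data $\beta_k-B\zeta_k$ tend to zero in norm.

Let $x_k\ge0$ be any sequence. Along a subsequence $\theta_k(x_k)\to\theta_*$, and $x_k$ either converges or tends to infinity. In the first case $G_k(x_k)\rightharpoonup0$, as just shown. In the second case, every weak limit of $G_k(x_k+\cdot)$ solves problem (a) with $\theta=\theta_*$. So again $G_k(x_k)\rightharpoonup0$.

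By (8) and the norm continuity of $\widetilde K_\theta$ in $\theta$, it follows that $\sup_x\|\widetilde K_{\theta_k(x)}G_k(x)\|_Y\to0$. Now (5) gives $\|G_k\|_{\mathcal X}\to0$, a contradiction.

**Step 2: weights.** For $\eta>0$, apply (13) to $G_\eta=G/(\omega+\eta)$. Its source is
$$\frac{S}{\omega+\eta}-\frac{\omega'}{\omega+\eta}\,v_1G_\eta\in\mathcal Y_0,$$
which has norm at most $1+2\sigma\|G_\eta\|_{\mathcal X}$. For small $\sigma$ the last term can be absorbed. Letting $\eta\to0$ gives (12).

**Step 3: existence.** Apply the method of continuity to the paths $\theta_w+t(\theta-\theta_w)$, $0\le t\le1$. By (13), it suffices to treat $\theta\equiv\theta_w$. We drop the subscript $\theta_w$.

Let $v^\sharp=(-v_1,v_\perp)$. Extend $S$ from $[0,k]$ to $[0,2k]$ by $S(x,v)=S(2k-x,v^\sharp)$. On $[0,2k]$ consider
$$v_1\partial_xF+LF=S,$$
with inflow $\beta(v)$ at $0$ and $\beta(v^\sharp)$ at $2k$. By (8), $\mathcal TK$ is compact on $\mathcal W([0,2k])$. By Lemma 3(c) and the Fredholm alternative, there is a unique solution $F$.

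Uniqueness gives $F(x,v)=F(2k-x,v^\sharp)$. The flux $J(F)$ is constant, and $F(k)$ is even in $v_1$. Hence $J(F)=(0,\zeta_0,0,0,0)$ for some $\zeta_0$. Put
$$\tau=\ell(F-\zeta_0M_w),\qquad G_k=F-\zeta_0M_w-M'\tau .$$
Then $G_k(x)\in X_0$ and $\tau'=-\lambda(LG_k)$. So $G_k$ solves (11) on $[0,2k]$, with $\zeta=(\zeta_0,\tau(0))$.

Apply (13) to $\min(1,(2-x/k)_+)\,G_k$. By symmetry, $N_k:=\sup_{[0,2k]}\|G_k\|$ equals $\sup_{[0,k]}\|G_k\|$. Therefore
$$N_k+|\zeta|\le C\big(\|S\|_{\mathcal Y}+\|\beta\|+N_k/k\big).$$
This is a uniform bound for large $k$. A weak limit as $k\to\infty$ solves (11). ∎

## 4. Proof of Theorem B

Take $\sigma$ small as in Proposition 4, with $\Theta=\{\theta_w\}$. Again we drop the subscript $\theta_w$. Consider the map
$$(f,p,\theta;u,h)\longmapsto\Big(v_1\partial_xf-2Q(\mathcal M[p,u,\theta],f)-Q(f,f),\ \ f(0)+\mathcal M[p,u,\theta]-M_w-h\Big).$$
Here $f$ lies in the space $\{e^{\sigma x}f\in\mathcal W,\ J(f)=0\}$. The first component lies in the space $\{e^{\sigma x}S\in\mathcal Y,\ \int\varphi S\,dv=0\}$. By Lemma 1 the map is analytic. Its zeros give solutions $F=\mathcal M[p,u,\theta]+f$ of (1).

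At $(0,1,\theta_w;0,0)$, the derivative in $(f,p,\theta)$ is
$$(f,\zeta)\longmapsto(v_1\partial_xf+Lf,\ f(0)+B\zeta).$$
Write $f=M'\tau+G$ with $\tau=\ell(f)$, so that $G(x)\in X_0$. The image equals $(S,\beta)$ exactly when
$$v_1\partial_xG+\mathcal AG=\Pi S,\qquad \tau(x)=-\int_x^\infty\lambda(S-LG)\,dy,\qquad G(0)+B\big(\zeta+(0,\tau(0))\big)=\beta.$$
By Proposition 4, with $\omega$ a multiple of $e^{-\sigma x}$, this derivative is an isomorphism. The analytic implicit function theorem gives the family of solutions and its decay estimate. Lemma 2 gives positivity.

The implicit function theorem also gives **local uniqueness**. For each $a<1/2$ and each small $\sigma$, the family contains every solution for which
$$\varepsilon+|p-1|+|\theta_\infty-\theta_w|+\sup_xe^{\sigma x}\|F(x)-M_\infty\|_a$$
is sufficiently small.

Three consequences follow.

- If $h$ is even in $v_\perp$, so is $F$. Hence the $U$-component of $\theta_C$ vanishes.
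- For $h=0$ and small $u$, the solution does not depend on the choice of $(a,\sigma)$.
- For $u=0$ and $h=\mathcal M[p,0,\theta]-M_w$, the solution is constant and $(p_C,\theta_C)=(p,\theta)$. Hence $D_h(p_C,\theta_C)B$ is the identity at the origin, and $D_h(p_C,\theta_C)$ is onto nearby.

It remains to show that $p_1<0$. Let $\dot F=\partial_uF$ at $(u,h)=(0,0)$. Then
$$v_1\partial_x\dot F+L\dot F=0,\qquad \dot F(0)|_{v_1>0}=0,\qquad \dot F(x)\to q:=\Big(p_1+v_1+\tfrac{T_1}2(|v|^2-5)\Big)M_w.\tag{14}$$
The convergence is exponential in every $X_{a_1}$ with $a_1<1/2$. The function $(v_1\dot F,\dot F)$ is nonincreasing, is nonpositive at $x=0$, and tends to $2p_1$. So $p_1\le0$. If $p_1=0$, then $L\dot F=0$, hence $\dot F=0$. This contradicts $q\ne0$. ∎

## 5. The nonlinear problem along a path of Maxwellians

### Normalization

The momentum flux $P=\int v_1^2F\,dv=p(1+u^2/T_\infty)$ of a solution is constant. Replace $F(x)$ by $P^{-1}F(x/P)$, which solves the same equation. With $r=1/P$, problem (1) becomes
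$$v_1\partial_xF=Q(F,F),\qquad F(0)=r(M_w+h),\qquad F(x)\to\bar M:=\mathcal M\Big[\frac{T_\infty}{T_\infty+u^2},u,\theta_\infty\Big].\tag{15}$$
We regard $r$ as an unknown. It determines the pressure through $p=T_\infty/(r(T_\infty+u^2))$.

Put $m=u/(T_\infty+u^2)$, $\bar\theta=(\bar U,\bar T)=\ell(\bar M)$ and $\bar g=\bar M-M_{\bar\theta}$. Direct computation gives
$$\bar U=U_\infty,\qquad T_\infty\le\bar T\le T_\infty+u^2,\qquad J(\bar g)=m\Big(1,\,0,\,U_\infty,\,\tfrac12(5T_\infty+u^2+|U_\infty|^2)\Big).\tag{16}$$

Fix compact convex sets $\Theta_0\subset\operatorname{int}\Theta$ and $\Theta\subset\mathbb R^2\times(0,\frac1{2a})$, with $\theta_w\in\operatorname{int}\Theta_0$. Let $\theta_\infty$ range over a compact subset of $\operatorname{int}\Theta_0$. Then $\|\bar g\|\le C|u|$. Fix $\sigma$ as in Proposition 4. Fix a smooth function $\chi$ with $0\le\chi\le1$, supported in $\operatorname{int}\Theta$ and equal to $1$ on $\Theta_0$. Constants may depend on all these choices.

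### The system

Given a solution of (15), write
$$\theta=\ell(F),\qquad F=M_\theta+g,\qquad g=\bar g+G,\qquad \zeta=(1-r,\ \theta(0)-\theta_w).$$
Suppose that $\theta$ stays in $\Theta_0$. Then $G\in\mathcal W_0$. Since $Q(F,F)=-L_\theta g+Q(g,g)$, applying $\lambda$ and $\Pi_\theta$ to the equation gives
$$\theta'=\chi(\theta)\,\lambda\big(-L_\theta g+Q(g,g)\big),\qquad\theta(0)=\theta_w+\zeta',\tag{17}$$
$$v_1\partial_xG+\mathcal A_\theta G=-\mathcal A_\theta\bar g+\Pi_\theta Q(g,g).\tag{18}$$
The boundary condition becomes
$$G(0)+B\zeta=(1-\zeta_0)h-\bar g-\big(M_{\theta_w+\zeta'}-M_w-M_{\theta_w}'\zeta'\big).\tag{19}$$
Conversely, a solution of (17)–(19) for which $\theta$ stays in $\Theta_0$ satisfies the equation and the inflow condition in (15).

**Proposition 5.** *There is $\delta>0$ such that, for small $\varepsilon$, system (17)–(19) has exactly one solution with $G\in\mathcal W_0$ and $\|G\|_{\mathcal X}+|\zeta|\le\delta$. It satisfies*
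$$\|G\|_{\mathcal X}+|\zeta|+\|\theta'\|_\infty\le C\varepsilon .$$
*The vector $\zeta$ is Lipschitz in $(u,\theta_\infty,h)$ and $C^{1,1}$ in $(u,\theta_\infty)$.*

*Proof.* Consider the set of pairs $(G,\zeta)$, with $G\in\mathcal X$ taking values in $X_0$, such that $\|G\|_{\mathcal X}+|\zeta|\le\delta$. It is complete for the metric
$$d=\operatorname*{ess\,sup}_xe^{-\sigma x}\|G_1(x)-G_2(x)\|+|\zeta_1-\zeta_2|.$$

Let $\varepsilon\le\delta$. Given $(G,\zeta)$ in this set, solve the ordinary differential equation (17). Its right side is $O(\delta)$ and is $O(\delta)$-Lipschitz in $\theta$. The cutoff keeps $\theta$ in $\Theta$. For small $\delta$, Proposition 4 therefore applies to this path.

Let $(\widetilde G,\widetilde\zeta)$ solve (11) with the right sides of (18) and (19) as data. Its size is at most $C(\varepsilon+\delta^2)$. This is at most $\delta$ if $\delta$ and $\varepsilon/\delta$ are small.

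Take two pairs at distance $d$, and denote differences by $\Delta$. From (17),
$$|\Delta\theta'|\le C\delta|\Delta\theta|+C\|\Delta G\|.$$
Once $C\delta\le\sigma/2$, Gronwall's inequality gives $|\Delta\theta(x)|\le Cde^{\sigma x}$.

The difference $(\Delta\widetilde G,\Delta\widetilde\zeta)$ solves (11) along $\theta_1$, with source
$$-(\mathcal A_{\theta_1}-\mathcal A_{\theta_2})(\bar g+\widetilde G_2)+\Pi_{\theta_1}Q(g_1,g_1)-\Pi_{\theta_2}Q(g_2,g_2).$$
This source has norm at most $C\delta(|\Delta\theta|+\|\Delta G\|)\le C\delta de^{\sigma x}$. The boundary datum is $O(\delta d)$. By (12), the images are at distance at most $C\delta d$. So the map is a contraction for small $\delta$.

The size $N$ of the fixed point satisfies $N\le C(\varepsilon+\delta N)$. Hence $N\le C\varepsilon$, and (17) bounds $\theta'$.

The same difference estimates hold with the weight $e^{\sigma x/2}$. A change of size $t$ in $(u,\theta_\infty,h)$ adds $O(t)$ to each right side. For the fixed points we obtain
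$$|\Delta\theta(x)|+\|\Delta G(x)\|+|\Delta\zeta|\le Cte^{\sigma x/2}.\tag{20}$$

Now take three equally spaced values of $(u,\theta_\infty)$, with spacing $t$. Expand (17)–(19) by Taylor's formula about the middle solution. By (20), the second differences $\Delta^2$ satisfy
$$|(\Delta^2\theta)'|\le C\delta|\Delta^2\theta|+C\|\Delta^2G\|+Ct^2e^{\sigma x}.$$
Also $(\Delta^2G,\Delta^2\zeta)$ solves (11), with source bounded by $C\delta(|\Delta^2\theta|+\|\Delta^2G\|)+Ct^2e^{\sigma x}$ and boundary datum bounded by $C\delta|\Delta^2\zeta|+Ct^2$. The estimate used for the contraction now gives $|\Delta^2\zeta|\le Ct^2$. A continuous function with such second differences is $C^{1,1}$. ∎

## 6. The slow dynamics

By (8), $\mathcal A_\theta:X\to Y$ is Fredholm of index zero. So is its restriction $X_0\to Y_0$, because both subspaces have codimension 8. The restriction is injective by Lemma 3(a), hence invertible. Define
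$$\gamma(\theta)=\bar g-(\mathcal A_\theta|_{X_0})^{-1}\mathcal A_\theta\bar g,\qquad b(\theta)=-\lambda(L_\theta\gamma(\theta)).$$
Then $\gamma=O(|u|)$ in $C^1(\Theta;X)$. Since $\mathcal A_\theta\gamma=0$ and $\gamma-\bar g\in X_0$,
$$L_\theta\gamma=-v_1M_\theta'b,\qquad J(\gamma)=J(\bar g).\tag{21}$$
Argument (10), applied to the constant function $\gamma(\theta)$ on $\mathbb R$, shows that $\gamma(\theta)\in X_{a_1}$ for all $a_1<1/(2T)$.

We compute $b=(b_2,b_3,b_4)$. With $\xi=v-(0,U)$, set
$$\alpha_i=\xi_1\xi_iM_\theta\quad(i=2,3),\qquad \alpha_4=\tfrac12\xi_1(|\xi|^2-5T)M_\theta .$$
These functions are orthogonal to $\ker L_\theta$, and
$$v_1M_\theta'b=\frac{b_2\alpha_2+b_3\alpha_3}{T}+\frac{b_4\alpha_4}{T^2}.$$
The viscosity and heat conductivity are
$$\mu=T^{-1}(L_\theta^{-1}\alpha_2,\alpha_2),\qquad\kappa=T^{-2}(L_\theta^{-1}\alpha_4,\alpha_4).$$
By translation and scaling in $v$, each is a positive constant times $\sqrt T$.

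Pair (21) with $L_\theta^{-1}\alpha_i$. The cross terms vanish by parity in $\xi_2$ and $\xi_3$. Thus $(\alpha_i,\gamma)=-\mu b_i$ for $i=2,3$, and $(\alpha_4,\gamma)=-\kappa b_4$.

On the other hand, these inner products are combinations of the fluxes (16):
$$(\alpha_i,\gamma)=m(U_\infty-U)_i,\qquad(\alpha_4,\gamma)=\tfrac m2\big(5(T_\infty-T)+u^2+|U_\infty-U|^2\big).$$
Since $\bar\theta-\theta_\infty=O(u^2)$, we conclude that
$$b(\theta)=mV(\theta;\bar\theta)+O(|u|^3)\quad\text{in }C^1(\Theta).\tag{22}$$

**Lemma 6.** *Let $(\theta,G,\zeta)$ be the solution of Proposition 5, and let $F=M_\theta+\bar g+G$. Then*
$$\theta'=\chi(\theta)\big[mV(\theta;\bar\theta)+\mathfrak e(x)\big],$$
*where, for every admissible $\omega$ with $|\theta-\bar\theta|\le\omega$,*
$$|\mathfrak e(x)|\le C\big(\varepsilon e^{-\sigma x}+u^2\omega(x)\big),\qquad\|F(x)-\bar M\|\le C\big(\varepsilon e^{-\sigma x}+\omega(x)\big).\tag{23}$$

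*Proof.* Since $Q(\bar M,\bar M)=0$, we have $L_{\bar\theta}\bar g=Q(\bar g,\bar g)$. Hence $\bar D:=\bar g-\gamma(\bar\theta)$ is $O(u^2)$ in $X$.

Put $D=G-\gamma(\theta)+\gamma(\bar\theta)\in\mathcal W_0$. Then $g=\gamma(\theta)+\bar D+D$ and $\|D\|_{\mathcal X}\le C\varepsilon$. By (21),
$$Q(F,F)=v_1M_\theta'b(\theta)-L_\theta D+Z(\theta,D),\qquad Z(\theta,D):=-L_\theta\bar D+Q(g,g).$$
The remainder satisfies $\|Z(\theta,D)-Z(\theta,0)\|_Y\le C\varepsilon\|D\|$, and $Z(\cdot,0)=O(u^2)$ in $C^1(\Theta;Y)$.

At $(\theta,D)=(\bar\theta,0)$ we have $F=\bar M$, so $Q(F,F)=0$. Therefore $\Pi_{\bar\theta}Z(\bar\theta,0)=0$ and $b(\bar\theta)+\lambda(Z(\bar\theta,0))=0$.

Subtract the second identity from the right side of (17), and use (22) together with $V(\bar\theta;\bar\theta)=0$. This gives the stated equation for $\theta$, with
$$|\mathfrak e|\le C\big(\|D\|+u^2|\theta-\bar\theta|\big).$$
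In particular $|\theta'|\le C(\|D\|+|u||\theta-\bar\theta|)$.

Equation (18) becomes
$$v_1\partial_xD+\mathcal A_\theta D=\Pi_\theta Z(\theta,D)-v_1\gamma'(\theta)\theta'.$$
The right side lies in $Y_0$ and has norm at most $C(\varepsilon\|D\|+u^2|\theta-\bar\theta|)$. Apply (12) with $\zeta=0$ and $\beta=D(0)$. We get
$$\|D(x)\|\le C\big(\varepsilon e^{-\sigma x}+u^2\omega(x)\big).$$
Since $\|F-\bar M\|\le C(|\theta-\bar\theta|+\|D\|)$, both bounds in (23) follow. ∎

We shall use the Lyapunov function
$$\Lambda=|T-\bar T|+\Lambda_0|U-\bar U|,$$
where $\Lambda_0\ge1$ is a large constant. Its derivative along $V(\cdot;\bar\theta)$ is
$$\rho=\frac{5|T-\bar T|-\operatorname{sgn}(T-\bar T)|U-\bar U|^2}{2\kappa}+\frac{\Lambda_0|U-\bar U|}{\mu}.$$
Since $\Theta$ is bounded, $\rho$ is comparable to $\Lambda$ if $\Lambda_0$ is large. So, for almost every $x$ with $\theta(x)\in\Theta_0$,
$$\Lambda'=m\rho+O(|\mathfrak e|),\qquad c\Lambda\le\rho\le C\Lambda .\tag{24}$$

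## 7. Proof of Theorem A

Along $\vartheta$, the component $U$ stays on the segment from $0$ to $U_\infty$. The component $T$ stays between $\min(1,T_\infty)$ and $\max(1,T_\infty+|U_\infty|^2/5)$. By the assumption on $a$, we can choose $\Theta_0$ to contain a fixed neighbourhood of all these orbits, for $\theta_\infty\in\Omega$. The Lyapunov function above, centred at $\theta_\infty$, gives $|\vartheta(s)-\theta_\infty|\le Ce^{-cs}$.

Let $u<0$, and take the solution of Proposition 5.

**Step 1: the cutoff is inactive.** Work on the maximal interval starting at $0$ on which $\theta\in\Theta_0$. Lemma 6 with constant $\omega$ gives
$$\theta'=-|m|V(\theta;\theta_\infty)+O(\varepsilon e^{-\sigma x}+u^2),\qquad\theta(0)=\theta_w+O(\varepsilon).$$
In the variable $s=|m|x$, the error is the sum of a term of size $O(|u|)$ and a term whose absolute value has integral $O(\varepsilon)$. By (24), $|\theta-\theta_\infty|\le Ce^{-cs}+C\varepsilon$.

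The Jacobian of $V$ at $\theta_\infty$ is diagonal with positive entries. So on a ball of fixed radius about $\theta_\infty$,
$$(V(\theta_1)-V(\theta_2))\cdot(\theta_1-\theta_2)\ge c|\theta_1-\theta_2|^2 .$$
Choose $s_0$, independent of small $\varepsilon$, such that $\theta$ and $\vartheta$ both lie in this ball for $s\ge s_0$. Use Gronwall's inequality for $s\le s_0$, and this monotonicity for $s\ge s_0$. We obtain
$$|\theta(x)-\vartheta(|m|x)|\le C\varepsilon.\tag{25}$$
For small $\varepsilon$, the path $\theta$ therefore never reaches $\partial\Theta_0$. So (25) holds for all $x\ge0$, and $F$ solves the Boltzmann equation.

**Step 2: convergence at infinity.** Write (24) as $\Lambda'\le-2c|u|\Lambda+C|\mathfrak e|$. For $\eta>0$, let $N<\infty$ be the least constant such that
$$\Lambda\le\omega:=N(e^{-c|u|x}+\eta).$$
This $\omega$ is admissible for small $|u|$. Integrating the inequality and using (23) gives $\Lambda\le Ce^{-c|u|x}+C|u|\omega$. Hence $N\le C+C|u|N$, so $N\le C$ uniformly in $\eta$. Letting $\eta\to0$ in (23), we find
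$$\|F(x)-\bar M\|\le Ce^{-c|u|x}.$$

Thus $F$ solves (15), with $r=1-\zeta_0=1+O(\varepsilon)$. Undo the normalization and set
$$p_S=\frac{T_\infty}{(1-\zeta_0)(T_\infty+u^2)}.$$
Proposition 5 gives the regularity of $p_S$, and Lemma 2 gives positivity. The first bound in (2) has just been proved. The second follows from (25) and $\|g\|\le C\varepsilon$, because $P|m|=(1+O(\varepsilon))|u|/T_\infty$ and $s|\vartheta'(s)|$ is bounded.

**Step 3: the expansion (3).** Let $h=0$. In the original variables put $f=F-M_w$. With $L=L_{\theta_w}$, it solves $v_1\partial_xf+Lf=Q(f,f)$. By Proposition 5, $\|f(x)\|\le C|u|(1+x)$.

Let $\Psi(x,v)=\dot F(x,v^\sharp)/M_w(v)$, with $\dot F$ as in (14). Its limit as $x\to\infty$ is the collision invariant
$$\Psi_\infty=p_1-v_1+\tfrac{T_1}2(|v|^2-5).$$
Using (14) with $a_1=(1-a)/2$, we have $|\Psi-\Psi_\infty|\le Ce^{-cx}e^{a|v|^2/2}$. Also $v_1\partial_x(M_w\Psi)=L(M_w\Psi)$.

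The symmetry of $L$ extends to the pair $f$, $M_w\Psi$ by truncating $f$ in $v$ and using dominated convergence. Therefore
$$\frac d{dx}\int v_1\Psi f\,dv=\int\Psi\,Q(f,f)\,dv=\int(\Psi-\Psi_\infty)Q(f,f)\,dv=O\big(u^2(1+x)^2e^{-cx}\big).$$
At $x=0$ we have $\Psi f=0$, since $f$ vanishes for $v_1>0$ and $\Psi$ vanishes for $v_1<0$. Integrating over $x>0$ gives
$$O(u^2)=\int v_1\Psi_\infty(M_\infty-M_w)\,dv=\frac{pu}{T_\infty}\Big(p_1+\frac{T_1}2\big(5T_\infty+u^2+|U_\infty|^2-5\big)\Big)-(P-1).$$
Since $P=p+O(u^2)$ and $p=1+O(|u|)$, this is (3). ∎

## 8. Proof of Theorem C

**Step 1: the choice of $\Theta$.** For small $\varepsilon$,
$$\tfrac13\le\int_{v_1>0}v_1^2(M_w+h)\,dv\le P\le C .$$
Normalize as in (15). Then all the $F(x)$, and also $\bar M$, belong to the weak-$*$ compact set
$$\mathcal C=\Big\{0\le F\le3A/w_a:\ \int v_1^2F\,dv=1\Big\}.$$
The elements of $\mathcal C$ are uniformly bounded and have mass at least $c$ in a fixed ball. Hence $\nu[F]\ge c\langle v\rangle$ on $\mathcal C$.

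The set $\ell(\mathcal C)$ is a compact subset of $\mathbb R^2\times(0,\infty)$. By (16), $\theta_\infty$ lies within $u^2$ of it. Choose $\Theta_0$ to contain a neighbourhood of $\ell(\mathcal C)\cup\{\theta_w\}$. Then choose $\Theta$, and $a'\le a$ such that $T<1/(2a')$ on $\Theta$. We apply §§5–6 with the weight $w_{a'}$.

**Step 2: the total entropy production is small.** Put
$$\Phi[F]=\int v_1\Big(F\log\frac F{rM_w}-F+rM_w\Big)dv,$$
$$\mathcal D(F)=\frac1{16\pi}\iiint|v-v_*|\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,dn\,dv_*\,dv\ \ge0 .$$
For small $\eta>0$, the function $F^\eta=F+\eta M_w$ satisfies $v_1\partial_xF^\eta=Q(F^\eta,F^\eta)+O(\eta)$ in $Y$. Also $|\log F^\eta|\le C(\langle v\rangle^2+|\log\eta|)$. Thus
$$\frac d{dx}\Phi[F^\eta]=-\mathcal D(F^\eta)+O(\eta|\log\eta|).$$
Integrate over $[0,x]$, let $\eta\to0$ using Fatou's lemma, and then let $x\to\infty$. This gives
$$\int_0^\infty\mathcal D(F)\,dx\le\Phi[F(0)]-\Phi[\bar M].$$

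The expression in parentheses in $\Phi$ is nonnegative. So $\Phi[F(0)]$ is at most the contribution of $\{v_1>0\}$, which tends to zero with $\|h\|_a$. Also $\Phi[\bar M]=O(|u|)$, since it vanishes at $u=0$ by parity. Hence $\int_0^\infty\mathcal D(F)\,dx\to0$ as $\varepsilon\to0$, uniformly over the solutions considered.

**Step 3: every solution is close to a path of Maxwellians.** We claim that, uniformly as $\varepsilon\to0$,
$$\sup_x\|F(x)-M_{\ell(F(x))}\|_{a'}+|r-1|+|\ell(F(0))-\theta_w|\longrightarrow0.\tag{26}$$

Take solutions $F_k$ with $\varepsilon_k\to0$, and arbitrary points $x_k\ge0$. Along a subsequence $r_k\to r>0$, and $x_k$ either converges or tends to infinity. In the second case replace $F_k$ by $F_k(x_k+\cdot)$. Along a further subsequence, $F_k$ converges weakly to a function $F$ with values in $\mathcal C$. It is defined on $[0,\infty)$ in the first case and on $\mathbb R$ in the second.

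By Lemma 1(b), $F$ solves the Boltzmann equation. Moreover
$$(v_1\partial_x+\nu[F_k])(F_k-F)=S_k:=Q^+(F_k+F,F_k-F)-F\nu[F_k-F],$$
and $S_k(x)\to0$ in $L^2$ for each $x$, with a uniform bound.

Apply Duhamel's formula. The inflow term tends to zero in $X_a$, locally uniformly in $x$: in the first case the data converge, and in the second the boundary recedes to $-\infty$. On $\{|v_1|\ge\eta\}$ the kernel of $\mathcal T$ is at most $\eta^{-1}e^{-c|x-y|}$. The set $\{|v_1|<\eta\}$ contributes $O(\eta^{1/2})$ to the $L^2$ norm of $F_k-F$. It follows that $F_k(x)\to F(x)$ in $L^2$. By equicontinuity, this convergence is locally uniform in $x$.

Lemma 1(b) and (c) now show that $S_k\to0$ in $Y$, locally uniformly in $x$. By (5), $F_k\to F$ in $X_a$, locally uniformly in $x$.

By Step 2 and Fatou's lemma, $\mathcal D(F(x))=0$ for almost every $x$. By the equality case of the H-theorem [CIP, §3.2], $F(x)$ is a Maxwellian. So $Q(F,F)=0$, and $F$ does not depend on $x$. Its mass flux is $0$ and its momentum flux is $1$. Thus $F=M_{\ell(F)}$.

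In the first case, also $F=rM_w$ for $v_1>0$. So $r=1$ and $\ell(F)=\theta_w$. This proves (26).

For small $\varepsilon$, (26) shows that the decomposition in §5 of any solution satisfies $\|G\|_{\mathcal X}+|\zeta|\le\delta$. It is therefore the unique solution of Proposition 5. This proves assertion 2.

**Step 4: the case $u\ge0$.** Since $F(x)\to\bar M$, we have $\Lambda(x)\to0$. By (24), $\Lambda'\ge cu\Lambda-C|\mathfrak e|$. Hence
$$\Lambda(x)\le C\int_x^\infty e^{-cu(y-x)}|\mathfrak e(y)|\,dy.$$
Let $N$ be the least constant with $\Lambda\le\omega:=N(e^{-\sigma x}+\eta)$. By (23),
$$\Lambda\le C\varepsilon e^{-\sigma x}+Cu\,\omega .$$
This also holds for $u=0$, when the term $u^2\omega$ in (23) is absent. So $N\le C\varepsilon$, uniformly in $\eta$. Letting $\eta\to0$, we obtain
$$|\theta(x)-\bar\theta|+\|F(x)-\bar M\|_{a'}\le C\varepsilon e^{-\sigma x}.\tag{27}$$

At $x=0$ this gives $\theta_\infty=\theta_w+O(\varepsilon)$. Also $p=1+O(\varepsilon)$. After undoing the normalization, both $F$ and the solution of Theorem B fall under the local uniqueness statement of §4, with the weight $w_{a'}$ and a small enough fixed rate. So they coincide. This proves assertion 1.

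**Step 5: fast decay for $u<0$.** Suppose that $\Lambda=O(e^{-C_1|u|x})$ in the normalized variables, with $C_1|u|\le\sigma$. Let $N<\infty$ be the least constant with
$$\Lambda\le\omega:=N\big(e^{-\sigma x}+\eta e^{-C_1|u|x}\big).$$
By (23) and (24), $|\Lambda'|\le C_2(|u|\omega+\varepsilon e^{-\sigma x})$, where $C_2$ does not depend on $C_1$. Integrating from $x$ to infinity gives
$$\Lambda\le\frac{C_2}{C_1}\,\omega+C\varepsilon e^{-\sigma x}.$$
Choose $C_1=2C_2$. Then $N\le C\varepsilon$, so (27) holds and we conclude as in Step 4. Since $P$ is bounded, this proves assertion 3 with $C_0=C_1\sup P$. ∎
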